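\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmcite}{Theorem}
\renewcommand{\thethmcite}{\Alph{thmcite}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathbf V}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\bK}{\mathbf K}
\newcommand{\bI}{\mathbf I}
\newcommand{\bM}{\mathbf M}
\newcommand{\bv}{\mathbf v}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
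\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}[1]{\langle #1\rangle}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\DeclareMathOperator*{\Res}{Res}

\title[The quantization condition in affine Toda theories]{Small-radius spectrum of affine Toda field theories: reflection coefficients and the quantization condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Affine Toda field theories are two-dimensional quantum field theories with exponential interactions, indexed by affine root systems. On a circle of small radius $R$ their zero mode is confined to an alcove of size $\ln(1/R)$. Ahn, Fateev, Kim, Rim and Yang predicted that the ground state energy is then given, to all orders in $1/\ln(1/R)$, by a quantization condition built from Toda reflection coefficients.

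We prove this prediction for every affine root system and every subcritical coupling constant. The result covers any fixed number of excited states, and the error is a positive power of $R$. The proof follows the zero mode through successive reflections on the walls of the alcove, each of which contributes one Liouville reflection coefficient. To show that the corners of the alcove do not contribute, we construct the higher-spin conserved charges of these theories non-perturbatively, using Gaussian Multiplicative Chaos.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Affine Toda field theories}
Let $e_0,\dots,e_r$ be the simple roots of an affine Kac--Moody algebra, projected to a Euclidean space $\V$ of dimension $r$. The associated affine Toda theory describes a $\V$-valued field $\phi$ with action
\[
\int\Big(\frac1{4\pi}|\nabla\phi|^2+\sum_{i=0}^r\mu_ie^{\gamma\ps{e_i,\phi}}\Big)d^2z,\qquad \mu_i>0 .
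\]
Without the term $i=0$ this is the action of a Toda Conformal Field Theory (CFT), which for $r=1$ is Liouville CFT.

The conformal theories are now accessible to probability. In Liouville CFT the structure constants \cite{KRV}, the spectral resolution \cite{GKRV} and the scattering matrix \cite{BGKRV} are known. Toda CFTs were constructed in \cite{CRV}, and Cercl\'e \cite{Cer} derived a family of their reflection coefficients. Less is known in the affine case. Guillarmou, Gunaratnam and Vargas \cite{GGV} constructed the simplest affine theory, the sinh-Gordon model, on a cylinder and showed that its spectrum is discrete.

In physics there is a precise prediction for the bottom of the spectrum on a thin cylinder. It was made by A.~and Al.~Zamolodchikov \cite{ZZ} for the sinh-Gordon model, by Ahn, Fateev, Kim, Rim and Yang \cite[Eq.~(48)]{AFKRY} for simply laced root systems, and by Ahn, Baseilhac, Fateev, Kim and Rim \cite[Eq.~(24)]{ABFKR} for non-simply laced ones. Its numerical agreement with the thermodynamic Bethe ansatz is a main test of the $S$-matrices conjectured for these actions. This article proves the prediction. In rank $r\geq2$ we know of no earlier proof of any term of the expansion it yields.

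\subsection{On a quantization condition: successive reflections in an alcove}

\subsubsection{Reflection coefficients, one wall at a time}
Our starting point is the mechanism behind \cite{Cer}. The average of the field over circles is a Brownian motion in $\V$, and each exponential term acts on it as a soft wall. In the regime studied there, a path decomposition shows that this process meets the walls of a Weyl chamber one at a time. Each encounter is a rank one problem and contributes a Liouville reflection coefficient. The coefficient attached to a word in the simple reflections is the product of these contributions.

We apply this idea to the \emph{affine} Weyl group. The walls now bound a simplex, and some words in the simple reflections are translations. After such a word a wave recovers its initial momentum, so the product of the reflection coefficients must compensate the phase due to the translation. This is the quantization condition, essentially as it is obtained heuristically in \cite{AFKRY}.

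The difficulty is to justify that the walls can be treated separately. In \cite{Cer} a drift keeps the process away from the corners. Here there is no drift, the path decomposition does not apply, and the process spends a fraction of its time near the corners which is only polynomially small in the size of the simplex. For generic soft walls one expects diffraction by the corners to spoil the expansion at a finite order. This difficulty is absent when $r=1$.

\subsubsection{Integrals of motion}
We rule out diffraction by using integrability. Classical affine Toda equations have infinitely many conserved densities \cite{DS,Wil}. Quantum versions were studied perturbatively in \cite{DGZ}, and Feigin and Frenkel \cite{FF} proved that all of them admit a deformation commuting with the screening operators. The latter is an algebraic statement about the free field, which amounts to conservation at first order in the $\mu_i$. A counting of dimensions due to Zamolodchikov \cite{Za} suggests that higher orders do not matter. We turn this argument into a proof. The closest probabilistic results are the Ward identities for the $\mathfrak{sl}_3$ Toda CFT \cite{CH} and for Dotsenko--Fateev integrals \cite{CerW}.

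\subsubsection{Reminders on affine reflection groups}\label{ss:groups}
See \cite{Hum,Kac} for background. We extend $\ps{\cdot,\cdot}$ bilinearly to $\V_\C$ and write $e^\vee=2e/|e|^2$. The vectors $e_0,\dots,e_r$ span $\V$, and $(\ps{e_i^\vee,e_j})$ is a Cartan matrix of affine type, twisted or not. Thus $\sum n_ie_i=0$ for some positive integers $n_i$. We assume that $\max|e_i|^2=2$ and $\gamma\in(0,\sqrt2)$, so that
\[
\gamma_i:=\gamma|e_i|\in(0,2).
\]
The reflections $s_i$ orthogonal to the $e_i$ generate a finite group $W$. We label the roots so that $s_1,\dots,s_r$ already generate it, and we set $\Phi=W\{e_0,\dots,e_r\}$. The \emph{alcove} is the simplex
\[
\cA=\{y\in\V:\ \ps{e_i,y}<\one_{i=0}\text{ for }0\leq i\leq r\}.
\]
The reflections $\hat s_i$ in its walls generate the group $\hat W=W\ltimes\Lambda$, where $\Lambda$ is a lattice of translations.

The image of the $i$-th wall by an element of $\hat W$ with linear part $w$ is called a \emph{mirror of type} $\pm we_i$. The type is well defined, because $\hat s_i$ and $\hat s_j$ are conjugate only if $i$ and $j$ are joined by a chain of simple edges, and then $|e_i|=|e_j|$. For $e\in\Phi$, let $m_e|e|$ be the number of mirrors of type $\pm e$ per unit length.

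Let $\Lambda^*_+$ be the set of $\varpi$ in the dual lattice of $\Lambda$ such that $\ps{\varpi,e_i}>0$ for $1\leq i\leq r$. By the reflection principle, the functions
\begin{equation}\label{eq:chi}
\chi_\varpi(y)=\mathrm{const}\cdot\sum_{s\in W}\det(s)\,e^{2\pi\ii\ps{s\varpi,y}},\qquad\varpi\in\Lambda_+^*,
\end{equation}
form an orthonormal basis of Dirichlet eigenfunctions of $-\frac12\Delta$ in $\cA$, with eigenvalues $2\pi^2|\varpi|^2$ \cite{Bera}. In the untwisted case $m_e=1$ for all $e$, and $\Lambda_+^*$ is the set of strictly dominant weights. Its shortest element is then the Weyl vector $\rho$.

\subsection{Presentation of the main results}

\subsubsection{The quantization condition}
Let $\bH$ be the Hamiltonian on the circle of radius one, defined in Subsection~\ref{ss:frame}. Its spectrum depends on the $\mu_i$ only through
\begin{equation}\label{eq:L}
L:=-\frac1{\gamma n_0}\sum_{i=0}^rn_i\ln\Big(\pi\mu_i\,l\Big(\frac{\gamma_i^2}4\Big)\Big),\qquad l(x)=\frac{\Gamma(x)}{\Gamma(1-x)}.
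\end{equation}
The Hamiltonian on a circle of radius $R$ is $R^{-1}\bH$, with $\mu_i$ replaced by $\mu_iR^{2+\gamma_i^2/2}$. So $R\to0$ corresponds to $L\to+\infty$, and $e^{-L}$ is proportional to a positive power of $R$.

For $e\in\Phi$ and $p\in\V_\C$ close to $0$, set
\[
G_e(p)=\Gamma\Big(1+\frac{\ii\gamma}2\ps{p,e}\Big)\Gamma\Big(1+\frac\ii\gamma\ps{p,e^\vee}\Big),\qquad\delta_e(p)=\frac1{2\ii}\ln\frac{G_e(p)}{G_e(-p)},\qquad\delta_e(0)=0.
\]
The $G_e$ are the factors of the Toda reflection coefficients of \cite{AFKRY,ABFKR,Cer}. For $\varpi\in\Lambda_+^*$ and $L$ large, the \emph{quantization condition}
\begin{equation}\label{eq:QC}
Lp+\sum_{e\in\Phi}m_e\,\delta_e(p)\,e=2\pi\varpi
\end{equation}
has a unique solution $p_\varpi(L)$ near $0$. This solution is real, and analytic in $1/L$.

\begin{theorem}\label{thm:main}
Consider any affine root system and any $\gamma\in(0,\sqrt2)$. Let $K>0$ be different from all the $|\varpi|$, $\varpi\in\Lambda^*_+$. There exist $C,\kappa>0$ with the following property. For $L$ large enough, the spectrum of $\bH$ in $[0,2\pi^2K^2/L^2]$, counted with multiplicity, consists of eigenvalues $\lambda_\varpi$ indexed by $\{\varpi\in\Lambda_+^*:|\varpi|<K\}$, and
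\[
\Big|\lambda_\varpi-\frac12|p_\varpi(L)|^2\Big|\leq Ce^{-\kappa L}.
\]
\end{theorem}

For untwisted root systems and $\varpi=\rho$ this is the prediction of \cite{AFKRY,ABFKR}. In their notation $b=\gamma/\sqrt2$, the momentum is $p/\sqrt2$, and the effective central charge is $r-12\lambda_\rho$. For instance, take a simply laced root system with Coxeter number $h$, and set $\ell=L-2h\gamma_E(\frac\gamma2+\frac1\gamma)$ with $\gamma_E$ the Euler constant. The expansion of the ground state energy starts with
\[
\lambda_\rho=\frac{2\pi^2|\rho|^2}{\ell^2}-\frac{\zeta(3)}3\Big(\frac{\gamma^3}8+\frac1{\gamma^3}\Big)\frac{(2\pi)^4}{\ell^5}\sum_{e\in\Phi}\ps{\rho,e}^4+O(\ell^{-7}).
\]

\subsubsection{Conserved charges}
Our second result requires no smallness of the $\mu_i$.

\begin{theorem}\label{thm:intro2}
Let $\gamma\in(0,\sqrt2)$ and $\mu_0,\dots,\mu_r>0$. For every quantum conserved density in the sense of Feigin and Frenkel, the corresponding regularized charge, inserted in the propagator $e^{-4\bH}$, converges in operator norm. The limit commutes with $e^{-t\bH}$ for all $t\geq0$.
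\end{theorem}

The precise statement is Theorem~\ref{thm:charges}. It also identifies the action of the charge far from the walls as a differential operator in the zero mode.

\subsection{Overview of the article and perspectives}

\subsubsection{Organization of the paper}
Section~\ref{sec:charges} constructs the charges. In Section~\ref{sec:waves} we use them to show that low energy states are, far from the walls, sums of plane waves whose momenta form one orbit of $W$. Section~\ref{sec:walls} computes the effect of one wall on these waves and then composes the reflections.

Besides standard facts, the proof relies on three published results: the Drinfeld--Sokolov construction, the theorem of Feigin and Frenkel, and the scattering theory of Liouville CFT. They are stated as Theorems~\ref{thm:DS}, \ref{thm:FF} and \ref{thm:BGKRV}.

\subsubsection{Questions left open}
We do not determine the best exponent $\kappa$. We neither prove nor use that the charges commute with one another. The thermodynamic Bethe ansatz, which should give the energy at every radius, is outside the scope of our method.

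\section{The Hamiltonian and its conserved charges}\label{sec:charges}
In this section we define $\bH$ and prove Theorem~\ref{thm:intro2}. The main estimate is Lemma~\ref{lem:disc}, which exploits the rotational symmetry of the interaction around a point. The constants $C,\kappa>0$ may change from line to line. In this section they are independent of the $\mu_i$ and locally uniform in $\gamma$.

\subsection{The probabilistic framework}\label{ss:frame}

\subsubsection{Gaussian Free Field and Gaussian Multiplicative Chaos}
Write $z=t+\ii\theta$ with $t\geq0$ and $\theta\in\T=\R/2\pi\Z$. Let $B$ be a standard Brownian motion in $\V$ started from $0$. Let $Y_t(\theta)=\sum_{n\neq0}Y_{t,n}e^{\ii n\theta}$ be an independent $\V$-valued centered Gaussian field whose coordinates are independent, with covariance $\sum_{n\geq1}\frac1ne^{-n|t-t'|}\cos n(\theta-\theta')$. The Gaussian Free Field is $X(z)=B_t+Y_t(\theta)$. Each of its coordinates has covariance
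\begin{equation}\label{eq:cov}
-\ln|e^{-z}-e^{-z'}|=-\ln|z-z'|+\operatorname{Re}\Big(\frac{z+z'}2+2\mathsf g(z-z')\Big),\qquad\mathsf g(z):=-\frac12\ln\frac{\sinh(z/2)}{z/2}.
\end{equation}

The process $(Y_t)$ is a stationary and reversible Ornstein--Uhlenbeck process. We denote by $\Omega$ its state space, equipped with the law of $Y_0$, and by $e^{-t\bP}$ its semigroup. A Wick monomial in the Fourier coefficients $\varphi_{n_1},\dots,\varphi_{n_k}$ of $\varphi\in\Omega$ is an eigenfunction of $\bP$ with eigenvalue $\sum|n_j|$. By hypercontractivity \cite{Nel}, $e^{-t\bP}$ is a contraction from $L^p(\Omega)$ to $L^q(\Omega)$ when $e^{-2t}(q-1)\leq p-1$.

With $X^\eps$ the circle average, the chaos measures are
\[
M_i(d^2z)=\lim_{\eps\to0}\eps^{\gamma_i^2/2}e^{\gamma\ps{e_i,X^\eps(z)}}d^2z=e^{\gamma\ps{e_i,B_t}}\wick{e^{\gamma\ps{e_i,Y_t(\theta)}}}\,dt\,d\theta.
\]
The same limit is obtained by truncating the Fourier series of $Y_t$. The mass of a disc, or of $[0,t]\times\T$, has finite moments of all orders in $(-\infty,4/\gamma_i^2)$ \cite{RV,Bere}.

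\subsubsection{The Hamiltonian}
Let $\cH=L^2(\V\times\Omega)$, with Lebesgue measure on $\V$. We use the bilinear pairing $(F,G)=\int\E[F(c,Y_0)G(c,Y_0)]dc$ and the notation
\[
\bv F(c)=\E[F(c,Y_0)],\qquad[F](c)=\|F(c,\cdot)\|_{L^2(\Omega)}.
\]
To a family of random variables $Z=(Z_c)_{c\in\V}$ we attach the operator
\[
\bK_t[Z]F(c,\varphi)=\E\big[Z_c\,F(c+B_t,Y_t)\mid Y_0=\varphi\big].
\]
Set $\mu_i(c)=\mu_ie^{\gamma\ps{e_i,c}}$, $\mu(c)=\sum_i\mu_i(c)$ and $U^t_c=\sum_i\mu_i(c)M_i([0,t]\times\T)$. As in \cite{GKRV,GGV}, the Markov property and reversibility show that
\[
T_t:=\bK_t[e^{-U^t}]=e^{-t\bH}
\]
is a strongly continuous semigroup of self-adjoint contractions. This defines $\bH$.

For $\mathcal J\subset\{0,\dots,r\}$ we define $T_t^{\mathcal J}$ by keeping only the terms $j\in\mathcal J$ in $U^t$. The free semigroup $T_t^\emptyset$ has generator $\bH^\emptyset=-\frac12\Delta+\bP$. Truncating first the Fourier series and then the potential exhibits $T_t$ as a strong limit of Feynman--Kac semigroups with bounded non-negative potentials. Hence $(1+\bH)^{-1}\leq(1+\bH^\emptyset)^{-1}$, that is,
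\begin{equation}\label{eq:forms}
\bH\geq-\tfrac12\Delta+\bP\quad\text{as quadratic forms.}
\end{equation}

\begin{lemma}\label{lem:basic}
For $t\geq1$ we have $\big[\bK_t[Z]F\big](c)\leq\|Z_c\|_4\,\E\big[[F]^2(c+B_t)\big]^{1/2}$. In particular $\|\bK_t[Z]\|\leq\sup_c\|Z_c\|_4$. Moreover, for $1\leq t\leq5$ and $\mathcal J'\subset\mathcal J$,
\begin{align}
\big[(T_t^{\mathcal J}-T_t^{\mathcal J'})F\big](c)&\leq C\Big(1\wedge\sum_{j\in\mathcal J\setminus\mathcal J'}\mu_j(c)\Big)^{1/4}\E\big[[F]^2(c+B_t)\big]^{1/2},\label{eq:in}\\
\big[T_t^{\mathcal J}F\big](c)&\leq C\Big(1+\sum_{j\in\mathcal J}\mu_j(c)\Big)^{-1}\E\big[[F]^2(c+B_t)\big]^{1/2}.\label{eq:out}
\end{align}
\end{lemma}

\begin{proof}
The operator $e^{-t\bP}$ is a contraction from $L^{3/2}$ to $L^3$. Therefore $\|g(Y_0)f(Y_t)\|_{4/3}\leq\|g\|_2\|f\|_2$. The first bound follows by testing against $g\in L^2(\Omega)$ and applying H\"older's inequality, first conditionally on $B$. For \eqref{eq:in} use $(1-e^{-x})^4\leq1\wedge x$. For \eqref{eq:out} use the negative moments of the chaos.
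\end{proof}

When $|Z|\leq1$, the first bound holds for all $t\geq0$ with $\|Z_c\|_4$ replaced by $1$, by Jensen's inequality. Consequently the semigroups $T_t^{\mathcal J}$ are bounded, locally uniformly in $t$, for any norm $\|\omega(c)F\|$ with $\ln\omega$ Lipschitz.

\subsection{Statement of the result}
A \emph{differential polynomial} $P[u]$ is a polynomial in the coordinates of $\partial u,\partial^2u,\dots$, where $u$ takes values in $\V_\C$ and $\partial=\partial_z$. We give $\partial^nu$ the weight $n$, and we write $P_n$ for the gradient of $P$ with respect to $\partial^nu$.

We call $P$, homogeneous of weight $d\geq2$, a \emph{conserved density} if there are differential polynomials $\Theta_0,\dots,\Theta_r$ of weight $d-2$ such that, for all $i$ and all holomorphic $u$,
\begin{equation}\label{eq:screen}
\Res_{x=z}\ P\Big[u-\frac\gamma2e_i\ln(\cdot-x)\Big](z)\,e^{\gamma\ps{e_i,u(x)}}=\partial_z\Big(\Theta_i[u](z)\,e^{\gamma\ps{e_i,u(z)}}\Big).
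\end{equation}
By Wick's theorem the left-hand side is the $i$-th screening operator applied to $P$. So \eqref{eq:screen} says that $\int P$ is a quantum integral of motion in the sense of \cite{FF}.

Let $\mathsf n$ be a formal centered Gaussian holomorphic field whose coordinates are independent, with covariance $\mathsf g(z-z')$. Expectations involving $\mathsf n$ are defined by Wick's rule. Set $\tilde P[u]=\E\,P[u+\mathsf n]$, which is again a differential polynomial. The \emph{vacuum polynomial} of $P$ is
\begin{equation}\label{eq:vacuum}
I_P(\nu)=\tilde P\big[z\mapsto\nu z/2\big],\qquad\nu\in\V_\C.
\end{equation}
It has degree at most $d$.

Fix a smooth radial probability density $\eta$ supported in the disc of radius $1/4$. Set $\eta_\eps=\eps^{-2}\eta(\cdot/\eps)$ and $X_\eps=X*\eta_\eps$. The regularized current and charge are
\begin{gather*}
J_\eps(z)=P[X_\eps](z),\qquad\Theta_{i,\eps}(z)=\int\eta_\eps(z-x)\,\Theta_i[X_\eps](x)\,M_i(d^2x),\\
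q_\eps(t)=\frac1{2\pi}\int_\T\Big(J_\eps-\pi\sum_i\mu_i(c)\Theta_{i,\eps}\Big)(t+\ii\theta)\,d\theta.
\end{gather*}

\begin{theorem}\label{thm:charges}
Let $P$ be a conserved density. As $\eps=2^{-n}\to0$, the operators $\bI_{P,\eps}=\bK_4[q_\eps(2)e^{-U^4}]$ converge in norm to an operator $\bI_P$. It satisfies $\|\bI_P\|\leq C$ and commutes with every $T_t$. Moreover, for $0<\sigma\leq1$,
\begin{equation}\label{eq:deep}
\big\|\one_{\mu(c)\leq\sigma}\big(\bv\,\bI_P-I_P(\nabla)e^{2\Delta}\bv\big)\big\|_{\cH\to L^2(\V)}\leq C\sigma^\kappa.
\end{equation}
The constants are locally uniform in $\gamma$ and in the coefficients of $P,\Theta_0,\dots,\Theta_r$.
\end{theorem}

\subsection{Local observables with spin}

\subsubsection{In the unit disc}
The field $X^*(e^{-t+\ii\theta})=B_t+Y_t(\theta)$ on the unit disc $\D$ has covariance $-\ln|w-w'|$. Let $M_j^*$ be its chaos measures, defined by circle averages in $\D$, so that $\E M_j^*=d^2w$.

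A \emph{local observable} of spin $m\in\Z_{\geq0}$ and charge $\alpha\in\{0,\gamma e_0,\dots,\gamma e_r\}$ is a measurable functional $\cO$ of a field on $\D$ such that $\cO(X^*)\in L^p$ for some $p>1$, and
\[
\cO(\phi+c)=e^{\ps{\alpha,c}}\cO(\phi),\qquad\cO\big(\phi(e^{\ii\theta}\cdot)\big)=e^{\ii m\theta}\cO(\phi).
\]
Its version at the point $z$ and the scale $\eps$ is
\[
\cO_\eps(z)=\eps^{-m+|\alpha|^2/2}\,\cO\big(\phi(z+\eps\,\cdot)\big).
\]

Let $u(w)=\sum_{n\geq1}u_nw^n$ be a $\V_\C$-valued polynomial and set $\mathcal N_u=\sum2n\ps{u_n,Y_{0,-n}}$. Then $\E[\mathcal N_u^2]=0$ and $\E[\mathcal N_uX^*(w)]=u(w)$. We call the map $u\mapsto\E[\cO(X^*)e^{\mathcal N_u}]$ the \emph{symbol} of $\cO$. We say that $\cO$ is \emph{null} if its symbol vanishes identically.

\begin{lemma}\label{lem:disc}
For $a\in[0,\infty)^{r+1}$ and $\phi=X^*$, define
\[
f^a_t(Y_0)=\E\big[\cO_{e^{-t}}(0)\,e^{-\sum_ja_jM_j^*(\D)}\mid Y_0\big].
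\]
Let $q<\infty$. For $t$ large enough, independently of $a$, we have $\|f_t^a\|_q\leq Ce^{mt}$. If $\cO$ is null, then $\|f^a_t\|_q\leq C(1+|a|)e^{-\kappa t}$.
\end{lemma}

\begin{proof}
\emph{Step 1: conditioning on the radial part.} The field $X^*(e^{-s}\cdot)-B_s$ is a copy of $X^*$ with boundary value $Y_s$. The Markov property gives
\begin{equation}\label{eq:markov}
f^a_{s+t}=e^{ms}\,\E\big[\mathcal M_s\,\mathbf R_sf_t^{a(s)}\big].
\end{equation}
Here the expectation is over $B$, and
\begin{gather*}
\mathcal M_s=e^{\ps{\alpha,B_s}-|\alpha|^2s/2},\qquad a_j(s)=a_j\,e^{\gamma\ps{e_j,B_s}-(2+\gamma_j^2/2)s},\\
\mathbf R_sf(Y_0)=\E\Big[f(Y_s)\exp\Big(-\sum_j\int_0^s\!\!\int_\T a_j(s')\wick{e^{\gamma\ps{e_j,Y_{s'}(\theta)}}}\,d\theta\,ds'\Big)\,\Big|\,Y_0,B\Big].
\end{gather*}
We have $|\mathbf R_sf|\leq e^{-s\bP}|f|$ and $|f_0^a|\leq\E[\,|\cO(X^*)|\mid Y_0]\in L^p$. So \eqref{eq:markov} with $t=0$ and hypercontractivity give the first claim. In the same way, \eqref{eq:markov} with a fixed large $s$ reduces the second claim to the case $q=2$.

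\emph{Step 2: a spectral bound.} Let $L^2_m$ be the space of $f\in L^2(\Omega)$ such that $f(\varphi(\cdot+\theta))=e^{\ii m\theta}f(\varphi)$. It is spanned by the Wick monomials with $\sum n_j=m$. Hence $\bP\geq m$ on $L_m^2$. The eigenspace of the eigenvalue $m$ consists of polynomials in the $\varphi_n$ with $n>0$, and the next eigenvalue is $m+2$. By rotation invariance, $f_t^a\in L^2_m$ for large $t$.

We claim that, for almost every path $B$,
\begin{equation}\label{eq:spin}
\|\mathbf R_sf\|_2\leq e^{-ms}\|f\|_2\qquad\text{for }f\in L^2_m.
\end{equation}
Truncate the Fourier series of $Y$ in the definition of $\mathbf R_s$, and replace the time integral by a Riemann sum with $n$ terms. The result is a product of $n$ operators $e^{-s\bP/n}$ and $n$ multiplications by rotation-invariant functions with values in $[0,1]$. Every factor preserves $L^2_m$, so the product satisfies \eqref{eq:spin}. By dominated convergence, these products converge strongly to $\mathbf R_s$ when $n\to\infty$ and then the truncation is removed. This proves \eqref{eq:spin}. Together with \eqref{eq:markov} it yields
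\begin{equation}\label{eq:contr}
\|f^a_{s+t}\|_2\leq\E\big[\mathcal M_s\|f_t^{a(s)}\|_2\big].
\end{equation}

\emph{Step 3: comparison with the free field.} We have $f^0_t=e^{mt}e^{-t\bP}f^0_0$. Differentiating the symbol with respect to the $u_n$ shows that $\E[f_0^0\,\bar g]=0$ for every polynomial $g$ in the $\varphi_n$, $n>0$. The semigroup preserves these polynomials. Hence $\|f_t^0\|_2\leq Ce^{-2t}$ for large $t$.

Next, pick $p_1\in(1,p)$ with conjugate exponent $p_2$, and $\vartheta>0$ with $\vartheta\max(4,p_2)\leq1$. Since $1-e^{-x}\leq x^\vartheta$,
\[
|f_t^a-f_t^0|\leq\E\big[|\cO_{e^{-t}}(0)|^{p_1}\mid Y_0\big]^{1/p_1}\ \E\Big[\Big(\sum_ja_jM^*_j(\D)\Big)^{\vartheta p_2}\Bigm|Y_0\Big]^{1/p_2}.
\]
The first conditional expectation equals $e^{Ct}e^{-t\bP}\E[\,|\cO(X^*)|^{p_1}\mid Y_0]$. By hypercontractivity, the first factor therefore has $L^4$ norm at most $Ce^{Ct}$ for large $t$. The second factor has $L^4$ norm at most $C|a|^\vartheta$. Thus
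\begin{equation}\label{eq:pert}
\|f_t^a\|_2\leq Ce^{-2t}+Ce^{Ct}|a|^\vartheta.
\end{equation}

\emph{Step 4: decay of the couplings.} We have
\[
\E[\mathcal M_s\,a_j(s)^\vartheta]=a_j^\vartheta\exp\Big(s\vartheta\big(\gamma\ps{\alpha,e_j}-2-\tfrac12\gamma_j^2+\tfrac12\vartheta\gamma_j^2\big)\Big).
\]
Since $\ps{e_i,e_j}\leq0$ for $i\neq j$, we always have $\gamma\ps{\alpha,e_j}\leq\gamma_j^2$. Since $\gamma_j<2$, the exponent is negative for $\vartheta$ small. Combining \eqref{eq:contr} and \eqref{eq:pert} we get
\[
\|f^a_{s+t}\|_2\leq Ce^{-2t}+C|a|^\vartheta e^{Ct-\kappa s}.
\]
It remains to take for $t$ a small fixed multiple of $s$.
\end{proof}

\subsubsection{On the cylinder}
Set $\mu_\alpha(c)=1$ if $\alpha=0$, and $\mu_\alpha(c)=\mu_i(c)$ if $\alpha=\gamma e_i$. From now on $\cO_\eps(z)$ is evaluated on the field $X$.

\begin{lemma}\label{lem:cyl}
Let $4\leq\tau\leq5$ and $2\leq\operatorname{Re}z\leq\tau-2$, and let $\eps$ be small enough. Then
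\[
\bK_\tau\big[\mu_\alpha(c)\cO_\eps(z)e^{-U^\tau}\big]=\bK_\tau[Z]
\]
for a family $Z$ with $\|Z_c\|_4\leq C\eps^{-m}(1\wedge\mu_\alpha(c))$. If $\cO$ is null, then also $\|Z_c\|_4\leq C\eps^\kappa$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the disc with center $z$ and radius $\varrho<1$. Let $Z_c$ be the conditional expectation of $\mu_\alpha(c)\cO_\eps(z)e^{-U_c^\tau}$ given the field outside $\mathcal D$. Write the values of $X$ on $\partial\mathcal D$ as $\bar X+\varphi$, with $\bar X$ their average. By the domain Markov property, the conditional law of $X(z+\varrho\,\cdot)-\bar X$ is that of $X^*$ given $Y_0=\varphi$. Since $\mathcal D$ does not meet $[0,1]\times\T$,
\[
|Z_c|\leq C\mu_\alpha(c)\,e^{-U_c^1}\,e^{\ps{\alpha,\bar X}}\,\big|f^a_{\ln(\varrho/\eps)}(\varphi)\big|,\qquad a_j=\mu_j(c)\,e^{\gamma\ps{e_j,\bar X}}\varrho^{2+\gamma_j^2/2}.
\]

We compare the law of $(\bar X,\varphi)$ with the product of the laws of $\bar X$ and $Y_0$. Use coordinates that are orthonormal for the product law. By Taylor expansion of the last term in \eqref{eq:cov}, the covariance matrix of $(\bar X,\varphi)$ is $1+\mathsf K$, where $\mathsf K$ has Hilbert--Schmidt norm $O(\varrho)$. Fix $\varrho$ so that this norm is at most $1/2$. The density with respect to the product law then has squared $L^2$ norm $\det(1-\mathsf K^2)^{-1/2}\leq C$.

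By the Cauchy--Schwarz inequality and Lemma~\ref{lem:disc} with $q=16$, the $L^8$ norm of $e^{\ps{\alpha,\bar X}}f^a_{\ln(\varrho/\eps)}(\varphi)$ is at most $C\eps^{-m}$. If $\cO$ is null, it is at most $C(1+\mu(c))\eps^\kappa$. Finally, the negative moments of the chaos give $\|e^{-U_c^1}\|_8\leq C(1+\mu(c))^{-2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:charges}}

\subsubsection{Symbols}
Introduce a third observable,
\[
S_{i,\eps}(z)=\frac{\pi\gamma}2\sum_{n\geq1}\ps{P_n[X_\eps](z),e_i}\int(\partial^{n-1}\eta_\eps)(z-x)\,M_i(d^2x).
\]
The quantities $J_\eps(z)$, $\Theta_{i,\eps}(z)$, $\partial\Theta_{i,\eps}(z)$ and $S_{i,\eps}(z)$ are all of the form $\cO_\eps(z)$. Their spins are $d$, $d-2$, $d-1$ and $d-1$. The first has charge $0$ and the others have charge $\gamma e_i$.

Evaluate them on $X^*$, for $\eps\leq1$ and $z$ near $0$. A smooth radial function has vanishing derivatives $\partial^n$, $n\geq1$, at the origin. Hence $\partial^jX^*_\eps(x)$ and $\partial^kX^*_\eps(x)$ have vanishing bilinear covariance for $j,k\geq1$, and no self-contraction occurs. (This calculus of holomorphic derivatives of the free field is classical, see \cite{KM,CerW}.) By the Girsanov theorem, the weight $e^{\mathcal N_u}$ shifts the field by $u$, and the weight $M^*_i(d^2x)$ shifts it by $-\gamma e_i\ln|\cdot-x|$. The second shift does not affect $\partial^nX_\eps^*(x)$, again by radial symmetry. The mean value property now gives
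\begin{equation}\label{eq:symb}
\E\big[J_\eps(z)e^{\mathcal N_u}\big]=P[u](z),\qquad\E\big[\Theta_{i,\eps}(z)e^{\mathcal N_u}\big]=\Theta_i[u](z)\,e^{\gamma\ps{e_i,u(z)}}.
\end{equation}

Let $\mathcal G=-\eta*\ln|\cdot|$, so that $\bar\partial\partial^n\mathcal G=-\frac\pi2\partial^{n-1}\eta$. The same rules and the chain rule give
\[
\E\big[S_{i,1}(0)e^{\mathcal N_u}\big]=\int_\D\partial_{\bar x}\Big(P\big[u+\gamma e_i\mathcal G(\cdot-x)\big](0)\,e^{\gamma\ps{e_i,u(x)}}\Big)d^2x.
\]
Outside the support of $\eta$ we have $\partial^n\mathcal G=-\frac12\partial^n\ln z$. By Stokes' formula, the integral is $\pi$ times the left-hand side of \eqref{eq:screen} at $z=0$. In view of \eqref{eq:symb}, the observables
\begin{equation}\label{eq:null}
J_1(0)-J_{1/2}(0),\qquad\Theta_{i,1}(0)-\Theta_{i,1/2}(0),\qquad S_{i,1}(0)-\pi\,\partial\Theta_{i,1}(0)
\end{equation}
are therefore null.

Apply Lemmas~\ref{lem:basic} and~\ref{lem:cyl}. They show that $\|\bI_{P,\eps}\|\leq C\eps^{-d}$ and, using the first two observables in \eqref{eq:null}, that $\|\bI_{P,\eps}-\bI_{P,\eps/2}\|\leq C\eps^\kappa$. So the limit $\bI_P$ exists, its norm is at most $C$, and
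\begin{equation}\label{eq:rate}
\|\bI_P-\bI_{P,\eps}\|\leq C\eps^\kappa.
\end{equation}

\subsubsection{Conservation}
Let $F,G$ be bounded functions with compact support in $c$. Let $\tau\in[4,5]$ and write $\av A=(G,\bK_\tau[Ae^{-U^\tau}]F)$. For $2\leq\operatorname{Re}z\leq\tau-2$ we have
\[
\bar\partial J_\eps(z)=\frac14\sum_n\Big\langle P_n[X_\eps](z),\int X\,\Delta\zeta_n\Big\rangle,\qquad\zeta_n=(\partial^{n-1}\eta_\eps)(z-\cdot).
\]
The covariance of $\int X\Delta\zeta_n$ with $X$ is $-2\pi\zeta_n$. Gaussian integration by parts thus replaces this factor by $-2\pi$ times the derivative in the direction $\zeta_n$. This is legitimate because the chaos masses have a moment of order larger than $1$.

The derivative does not act on $F$ or $G$, since $\zeta_n$ vanishes near $t=0$ and $t=\tau$. It does not act on $P_n[X_\eps](z)$ either, since $\int\partial^k\eta_\eps\,\partial^{n-1}\eta_\eps=0$ for $k\geq1$ by radial symmetry. Its action on $e^{-U^\tau}$ gives
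\[
\av{\bar\partial J_\eps(z)}=\sum_i\av{\mu_i(c)S_{i,\eps}(z)}.
\]
Now $\partial_t=2\bar\partial-\ii\partial_\theta=2\partial+\ii\partial_\theta$. Hence
\[
\frac d{dt}\av{q_\eps(t)}=\frac1\pi\sum_i\int_\T\av{\mu_i(c)(S_{i,\eps}-\pi\partial\Theta_{i,\eps})(t+\ii\theta)}\,d\theta=O\big(\eps^\kappa\|F\|\|G\|\big),
\]
because the third observable in \eqref{eq:null} is null. By the Markov property, $\av{q_\eps(2)}=(G,\bI_{P,\eps}T_{\tau-4}F)$ and $\av{q_\eps(\tau-2)}=(G,T_{\tau-4}\bI_{P,\eps}F)$. Letting $\eps\to0$, we find that $\bI_P$ commutes with $T_t$ for $t\leq1$, and therefore for all $t$.

\subsubsection{Action far from the walls}
Let $\bI^\emptyset_\eps=\bK_4[\frac1{2\pi}\int_\T J_\eps(2+\ii\theta)d\theta]$. We have $\|J_\eps(z)(1-e^{-U^4_c})\|_4\leq C\eps^{-d}\mu(c)^{1/8}$. Using Lemma~\ref{lem:cyl} for the terms $\Theta_{i,\eps}$, we obtain
\begin{equation}\label{eq:free}
\|\one_{\mu(c)\leq\sigma}(\bI_{P,\eps}-\bI_\eps^\emptyset)\|\leq C\eps^{-d}\sigma^{1/8}.
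\end{equation}

We claim that $\bv\,\bI^\emptyset_\eps=I_P(\nabla)e^{2\Delta}\bv$. By Fourier superposition and density, it suffices to test this identity on $F=e^{\ii\ps{p,c}}e^{\mathcal N(\varphi)}$, where $\mathcal N$ is a linear function of finitely many $\varphi_n$. Weighting by $F(c+B_4,Y_4)$ shifts $X$ by a function which is harmonic for $0<t<4$. The $\partial$-derivative of this function has the form $\frac{\ii p}2+\sum_{n\geq1}c_ne^{nz}$. By \eqref{eq:cov}, the self-contractions of the $\partial^jX_\eps(z)$ are those of the $\partial^j\mathsf n(z)$, so they turn $P$ into $\tilde P$. The average over $\theta$ removes every term containing some $c_n$, and leaves $I_P(\ii p)$. This proves the claim.

The bound \eqref{eq:deep} now follows from \eqref{eq:rate} and \eqref{eq:free}, by choosing $\eps$ of the order of a small power of $\sigma$.\qed

\section{On the eigenfunctions far from the walls}\label{sec:waves}
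In this section we show that low energy states are, inside the alcove, sums of $|W|$ plane waves up to an exponentially small error. We first check that the vacuum polynomials generate all the $W$-invariant polynomials. We then locate the low spectrum to leading order, and finally we diagonalize the charges on it.

A translation of the variable $c$ multiplies each $\mu_i$ by $e^{\gamma\ps{e_i,c_0}}$. It leaves $L$ and the spectrum unchanged. We may therefore assume that
\begin{equation}\label{eq:norm}
\pi\mu_i\,l(\gamma_i^2/4)=e^{-\gamma L\one_{i=0}}.
\end{equation}
A quantity is called \emph{negligible} if it is $O(e^{-\kappa L})$ for some $\kappa>0$, and $\approx$ denotes equality up to a negligible error. For any compact set $\cK\subset\cA$, the function $\mu(c)$ is negligible on $L\cK$.

Fix $K$ as in Theorem~\ref{thm:main}. Let $\Sigma=\{\varpi\in\Lambda_+^*:|\varpi|<K\}$, and let $\cE_L$ be the spectral subspace of $\bH$ for the interval $[0,2\pi^2K^2/L^2]$.

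\begin{proposition}\label{prop:waves}
Let $\cK\subset\cA$ be compact. For large $L$, the space $\cE_L$ has an asymptotically orthonormal basis $(\Psi_\varpi)_{\varpi\in\Sigma}$ with the following property. For each $\varpi$ there are $p\in\V_\C$ and numbers $(A_s)_{s\in W}$, depending on $L$, such that $Lp\to2\pi\varpi$, each $A_s$ has a non-zero limit, and
\begin{align}
T_1\Psi_\varpi&\approx e^{-\ps{p,p}/2}\,\Psi_\varpi&&\text{in }\cH,\label{eq:quasi}\\
\Psi_\varpi&\approx\Psi^{\rm pl}:=L^{-r/2}\sum_{s\in W}A_se^{\ii\ps{sp,c}}&&\text{in }L^2(L\cK\times\Omega).\label{eq:plane}
\end{align}
\end{proposition}

\subsection{The vacuum polynomials}
In this subsection $\gamma$ is a complex parameter. Rewrite \eqref{eq:screen} in the variable $v=\gamma u$, divide by $\gamma^2$, and absorb this factor in $\Theta_i$. In each weight we get a finite linear system for $(P,\Theta_0,\dots,\Theta_r)$ whose coefficients are polynomials in $\gamma^2$. At $\gamma=0$ it states that $\sum_n\ps{P_n[v],e_i}\,\partial^{n-1}e^{\ps{e_i,v}}$ is a total derivative for each $i$. In other words, $P$ is a \emph{classical} conserved density of the equation $\partial\bar\partial v=\sum_ie_ie^{\ps{e_i,v}}$.

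Realize the affine algebra, without center and derivation, in its principal gradation inside $\mathfrak g[\lambda,\lambda^{-1}]$, where $\mathfrak g$ is a simple Lie algebra \cite[Chapter~8]{Kac}. Its part of degree zero is identified with $\V_\C$. This is a Cartan subalgebra of $\mathfrak g$ in the untwisted case, and its subspace fixed by a diagram automorphism in the twisted case. Let $\lambda E$ be the sum of the Chevalley generators of degree one.

\begin{thmcite}[Drinfeld--Sokolov \cite{DS}, Wilson \cite{Wil}]\label{thm:DS}
There are $\mathfrak g$-valued differential polynomials $N_k$ and $h_k$, $k\geq1$, such that $\exp(\operatorname{ad}\sum_k\lambda^{-k}N_k[v])$ transforms $\partial+\partial v+\lambda E$ into $\partial+\lambda E+\sum_k\lambda^{-k}h_k[v]$. The coordinates of $h_k$ are classical conserved densities of weight $k+1$.
\end{thmcite}

\begin{thmcite}[{Feigin--Frenkel \cite[Theorem 4.7.3]{FF}}]\label{thm:FF}
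For any affine algebra, every classical conserved density is the value at $\gamma=0$ of a solution of the above linear system over $\C[[\gamma^2]]$.
\end{thmcite}

By the Smith normal form, the solution in Theorem~\ref{thm:FF} can be chosen polynomial in $\gamma^2$. Returning to the variable $u$, we get conserved densities that depend polynomially on $\gamma$, together with their $\Theta_i$. We call them \emph{polynomial families}.

The next lemma reflects the known fact that these densities belong to a $W$-algebra \cite{FF}. We give a direct Coulomb gas argument.

\begin{lemma}\label{lem:inv}
The vacuum polynomial of a polynomial family is $W$-invariant.
\end{lemma}

\begin{proof}
Fix $i$ and write $\alpha=\gamma e_i$. Since $I_P$ is polynomial in $\gamma$, it is enough to prove that $I_P\circ s_i=I_P$ when $-\ps{\alpha,\alpha}/2$ is a large even integer $2N$.

Expand the function in \eqref{eq:screen} in powers of $(z-x)^{-1}$ and integrate by parts. This shows that the sum of its residues $\Res_{x=z}$ and $\Res_{z=x}$ is a total derivative. So the residue $\Res_{z=x}$ is a total derivative too. In this last identity replace $u$ by $u+\mathsf n$ and take the expectation. We get, for some differential polynomial $\Theta$,
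\begin{equation}\label{eq:screencyl}
\Res_{z=x}\ \tilde P\Big[u-\frac\alpha2\ln\sinh\frac{\cdot-x}2\Big](z)\,e^{\ps{\alpha,u(x)}}=\partial_x\big(\Theta[u](x)\,e^{\ps{\alpha,u(x)}}\big).
\end{equation}

Take $\nu\perp e_i$ and distinct points $x_1,\dots,x_n\in\ii\T$, and set
\[
u(z)=\frac{\nu z}2-\frac\alpha2\sum_{k=1}^n\ln\sinh\frac{z-x_k}2,\qquad\mathcal W=\prod_{k<k'}\sinh^{2N}\frac{x_k-x_{k'}}2.
\]
The function $\tilde P[u]$ is meromorphic and $2\pi\ii$-periodic, and it tends to $I_P(\nu\mp n\alpha/2)$ as $\operatorname{Re}z\to\pm\infty$. Hence
\[
I_P(\nu-n\alpha/2)-I_P(\nu+n\alpha/2)=\sum_k\Res_{z=x_k}\tilde P[u](z).
\]
Let $u_k$ be $u$ with its $k$-th logarithm removed. As a function of $x_k$, the weight $\mathcal W$ is proportional to $e^{\ps{\alpha,u_k(x_k)}}$. By \eqref{eq:screencyl}, $\mathcal W$ times the $k$-th residue is then the $x_k$-derivative of $\mathcal W\,\Theta[u_k](x_k)$. For $N$ large this last function is smooth and periodic. Integrate over $(\ii\T)^n$, where $\mathcal W$ has constant sign. We get $I_P(\nu-n\alpha/2)=I_P(\nu+n\alpha/2)$ for all $n\geq1$ and all $\nu\perp e_i$. As $I_P$ is a polynomial, this proves that $I_P\circ s_i=I_P$.
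\end{proof}

\begin{lemma}\label{lem:gen}
Let $w$ be a homogeneous $W$-invariant polynomial. There are polynomial families $P^1,\dots,P^n$, a non-zero polynomial $D$ and a polynomial $\mathsf Q$ such that
\[
D(\gamma)\,w=\mathsf Q(\gamma,I_{P^1},\dots,I_{P^n})\qquad\text{for all }\gamma.
\]
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:DS} with $\partial v=y$ constant, and write $h_k(y)$ for the value of $h_k$. The $N_k$ are then constant, so $y+\lambda E$ is conjugate to $\lambda E+\sum\lambda^{-k}h_k(y)$. Evaluate an invariant polynomial of $\mathfrak g$ on both elements and compare the coefficients of $\lambda^0$. This shows that its restriction to $\V_\C$ is a polynomial in the coordinates of the $h_k(y)$.

Every $W$-invariant polynomial is such a restriction. In the untwisted case this is Chevalley's theorem. In the twisted classical cases, the restrictions include the even power sums, which generate the invariants. For $E_6^{(2)}$ the basic invariants of degrees $5$ and $9$ restrict to zero, and for $D_4^{(3)}$ those of degree $4$ restrict to multiples of $\ps{y,y}^2$. The remaining ones, of degrees $2,6,8,12$ and $2,6$ respectively, thus have $0$ as their only common zero in $\V_\C$. The product of their degrees is $|W|$, so they generate the invariants.

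Deform the coordinates of the $h_k$ of weight at most $\deg w$ into polynomial families $P^j$, of weights $d_j$. By \eqref{eq:vacuum}, $I_{P^j}(2y/\gamma)$ is a polynomial in $(\gamma,y)$. At $\gamma=0$ it reduces to the corresponding coordinate of $h_k(y)$, which is homogeneous of degree $d_j$. Consider the monomials $\prod_jI_{P^j}(2y/\gamma)^{a_j}$ with $\sum a_jd_j\leq\deg w$. By Lemma~\ref{lem:inv} they lie in the finite-dimensional space of invariants of degree at most $\deg w$. We have just seen that they span this space at $\gamma=0$. The result follows from Cramer's rule.
\end{proof}

The coupling constant we are interested in may be a root of $D$. We will avoid this by moving it slightly, using the next lemma.

\begin{lemma}\label{lem:gamma}
Let $T_1$ and $T_1'$ correspond to $\gamma$ and $\gamma'$ in a compact subset of $(0,\sqrt2)$, with the same $L$ in \eqref{eq:norm}. Then $\|T_1-T_1'\|\leq C|\gamma-\gamma'|^{1/4}$, uniformly in $L$.
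\end{lemma}

\begin{proof}
The Mehler semigroup of the Gaussian space of $Y$ maps $\wick{e^{\gamma\ps{e_i,Y}}}$ to $\wick{e^{\gamma e^{-s}\ps{e_i,Y}}}$ at time $s$. It is analytic on $L^p$ for $1<p<\infty$ \cite[Chapter~III]{Stein}. Start it from a slightly larger subcritical coupling, and treat the factor $e^{\gamma\ps{e_i,B_t}}$ conditionally on $B$. It follows that
\[
N_i(\gamma):=M_i([0,1]\times\T)\big/\big(\pi l(\gamma_i^2/4)\big)
\]
is locally Lipschitz in $\gamma$ with values in $L^p$, for some $p>1$. Thanks to the negative moments, $\gamma^{-1}\ln N_i(\gamma)$ is locally Lipschitz with values in $L^1$.

Now $e^{-U_c^1}=\prod_i\exp(-e^{\gamma x_i})$, with $x_i=\ps{e_i,c}-L\one_{i=0}+\gamma^{-1}\ln N_i(\gamma)$. The map $(\gamma,x)\mapsto\exp(-e^{\gamma x})$ is Lipschitz for $\gamma$ in our compact set and $x\in\R$. So the weights defining $T_1$ and $T_1'$ differ by $O(|\gamma-\gamma'|)$ in $L^1$, uniformly in $c$ and $L$. They are bounded by $1$, and Lemma~\ref{lem:basic} concludes the proof.
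\end{proof}

\subsection{The leading order}

\begin{lemma}\label{lem:lead}
For large $L$, the space $\cE_L$ has a basis $(\Psi^0_\varpi)_{\varpi\in\Sigma}$ such that
\[
\big\|\Psi_\varpi^0-L^{-r/2}(\one_\cA\chi_\varpi)(\cdot/L)\big\|\to0.
\]
Moreover, the distance from $2\pi^2K^2/L^2$ to the spectrum of $\bH$ is at least $1/(CL^2)$.
\end{lemma}

\begin{proof}
Let $\Psi\in\cE_L$ have norm one. By \eqref{eq:forms},
\[
\tfrac12\|\nabla\bv\Psi\|^2+\|\Psi-\bv\Psi\|^2\leq2\pi^2K^2/L^2.
\]
Apply \eqref{eq:out} to $e^\bH\Psi$. It shows that the mass of $\Psi$ at distance more than $\sqrt L$ from $L\cA$ tends to $0$. Along any sequence $L\to\infty$, the functions $L^{r/2}\bv\Psi(L\,\cdot)$ are therefore precompact in $L^2(\V)$. Their limits $u$ have norm one, belong to $H_0^1(\cA)$, and satisfy $\frac12\|\nabla u\|^2\leq2\pi^2K^2$. The min-max principle gives $\dim\cE_L\leq|\Sigma|$ for large $L$.

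Conversely, let $g\in C_c^\infty(\cA)$ and set $g_L=L^{-r/2}g(\cdot/L)$. By \eqref{eq:in} and duality, $T_1g_L\approx T_1^\emptyset g_L$. Hence
\[
L^2(1-T_1)g_L=(-\tfrac12\Delta g)_L+o(1)\quad\text{in }\cH.
\]
The min-max principle for $1-T_1$ gives $\dim\cE_L\geq|\Sigma|$. The same identity shows that the limits of eigenfunctions in $\cE_L$ are Dirichlet eigenfunctions. These limits thus span the same space as $(\chi_\varpi)_{\varpi\in\Sigma}$. We can then take for $\Psi_\varpi^0$ the projection of $L^{-r/2}(\one_\cA\chi_\varpi)(\cdot/L)$ onto $\cE_L$. The last claim follows by applying the dimension count to values slightly above and slightly below $K$.
\end{proof}

\subsection{Decomposition into plane waves}
For $\Psi\in\cH$ set
\[
u_\Psi(y)=L^{r/2}\,(e^{\Delta/2}\bv\Psi)(Ly).
\]
The map $\Psi\mapsto u_\Psi$ is bounded from $\cH$ to $C^n(\V)$, with norm at most polynomial in $L$. By Lemma~\ref{lem:lead}, $u_{\Psi^0_\varpi}\to\chi_\varpi$ in $L^2(\cA)$. The $\chi_\varpi$ are linearly independent on any open set. So for every compact $\cK\subset\cA$ with non-empty interior, and for large $L$,
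\begin{equation}\label{eq:inj}
\|\Psi\|\leq C\|u_\Psi\|_{L^2(\cK)},\qquad\Psi\in\cE_L.
\end{equation}

\begin{lemma}\label{lem:M}
Let $w$ be a homogeneous $W$-invariant polynomial, let $\cK$ be as above and let $n\geq0$. There is a linear map $\bM_w$ of $\cE_L$ such that
\[
w(\nabla)u_\Psi\approx u_{\bM_w\Psi}\quad\text{in }C^n(\cK),
\]
uniformly for $\Psi$ in the unit ball of $\cE_L$.
\end{lemma}

\begin{proof}
Let $\gamma'=\gamma+e^{-\sigma L}$, with $\sigma>0$ to be chosen. We denote with a prime the objects defined at coupling $\gamma'$. Let $\Pi$ and $\Pi'$ be the orthogonal projections onto $\cE_L$ and $\cE_L'$. By Lemma~\ref{lem:gamma} and the gap in Lemma~\ref{lem:lead}, $\|\Pi-\Pi'\|$ is negligible. In particular \eqref{eq:inj} also holds on $\cE_L'$.

Take $P^j$, $D$ and $\mathsf Q$ from Lemma~\ref{lem:gen}. By Theorem~\ref{thm:charges}, the operators $\hat\bI_j=\bI'_{P^j}e^{4\bH'}$ preserve $\cE'_L$ and are uniformly bounded on it. Let $\Psi\in\cE_L'$ have norm one, and set $\Psi_1=e^{4\bH'}\Psi$. Let $\cK'\subset\cA$ be a compact neighbourhood of $\cK$. By \eqref{eq:in} and \eqref{eq:deep},
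\[
\bv\Psi\approx e^{2\Delta}\bv\Psi_1,\qquad\bv\,\hat\bI_j\Psi\approx I_{P^j}(\nabla)e^{2\Delta}\bv\Psi_1\qquad\text{in }L^2(L\cK').
\]
These four functions are bounded in $L^2(\V)$. Convolving with derivatives of the Gaussian kernel, we deduce that
\[
I_{P^j}(\nabla/L)\,u_\Psi\approx u_{\hat\bI_j\Psi}
\]
on $\cK$, together with any fixed number of derivatives. The exponent $\kappa$ in this relation does not depend on $\sigma$.

Set $\bM'=L^{\deg w}D(\gamma')^{-1}\mathsf Q(\gamma',\hat\bI_1,\hat\bI_2,\dots)$, with any ordering of the factors. We have $|D(\gamma')|^{-1}\leq Ce^{\sigma L\deg D}$. If $\sigma$ is small enough, iterating the last relation therefore gives $w(\nabla)u_\Psi\approx u_{\bM'\Psi}$ in $C^n(\cK)$. By \eqref{eq:inj}, this forces $\|\bM'\|$ to be at most polynomial in $L$. Hence $\bM_w=\Pi\bM'\Pi'$ has the required property.
\end{proof}

From now on the coupling constant is $\gamma$ again. What remains is a perturbed form of the classical system of $W$-invariant differential equations \cite{Stb}.

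\begin{proof}[Proof of Proposition~\ref{prop:waves}]
We may assume that $\cK$ is convex with non-empty interior. We shrink it slightly a finite number of times below, which is harmless since we can start from a larger set.

\emph{Step 1: joint eigenvectors.} Let $w_1,\dots,w_r$ be basic invariants of $W$. Let $\bM_j=\bM_{w_j}$ be given by Lemma~\ref{lem:M}, with $n$ large. Test the relation of that lemma against smooth functions supported in $\cK$. This shows that the matrix of $\bM_j$ in the basis $(\Psi^0_\varpi)$ converges to the diagonal matrix with entries $w_j(2\pi\ii\varpi)$. The operators $w_j(\nabla)$ commute, so \eqref{eq:inj} shows that the commutators $[\bM_j,\bM_k]$ are negligible.

The points of $\Sigma$ lie in distinct orbits of $W$. So some fixed linear combination of the $\bM_j$ has simple and uniformly separated eigenvalues. Let $\Psi_\varpi=\Psi^0_\varpi+o(1)$ be its eigenvectors. Each $\bM_j$ commutes with this combination up to a negligible error, so its off-diagonal entries in the basis $(\Psi_\varpi)$ are negligible.

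Fix $\varpi$. It lies on no reflection hyperplane, so the map $(w_1,\dots,w_r)$ is locally invertible at $2\pi\ii\varpi$ \cite[\S3.13]{Hum}. The diagonal entries at $\varpi$ can thus be written $w_j(\ii\xi)$, for some $\xi\in\V_\C$ tending to $2\pi\varpi$. With $\Psi=\Psi_\varpi$ and $u=u_\Psi$, we have obtained
\begin{equation}\label{eq:holo}
w_j(\nabla)u\approx w_j(\ii\xi)\,u\quad\text{in }C^n(\cK),\qquad1\leq j\leq r.
\end{equation}

\emph{Step 2: solving the system.} The ring of polynomials is a free module of rank $|W|$ over the ring of invariants \cite[\S3.6]{Hum}. Let $\mathsf b_1=1,\mathsf b_2,\dots,\mathsf b_{|W|}$ be a basis, and set $\mathbf u=(\mathsf b_k(\nabla)u)_k$. Expand each polynomial $\nu_a\mathsf b_k(\nu)$ in this basis and use \eqref{eq:holo}. We find that $\partial_{y_a}\mathbf u\approx\mathsf B_a\mathbf u$ for certain constant matrices $\mathsf B_a$.

By construction, for each $s\in W$ the vector $(\mathsf b_k(\ii s\xi))_k$ is an eigenvector of $\mathsf B_a$ with eigenvalue $\ii(s\xi)_a$. These vectors form a basis, uniformly for $\xi$ near $2\pi\varpi$, because polynomials take arbitrary values on the $|W|$ points of the orbit. The coordinates $u_s$ of $\mathbf u$ in this basis satisfy $\nabla u_s\approx\ii(s\xi)u_s$ and $u=\sum_su_s$. Integrating along segments, we get
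\begin{equation}\label{eq:uplane}
u(y)\approx\sum_sA'_se^{\ii\ps{s\xi,y}}\quad\text{on }\cK.
\end{equation}
Since $u\to\chi_\varpi$, the $A_s'$ converge to the coefficients in \eqref{eq:chi}.

\emph{Step 3: back to $\Psi$.} Set $p=\xi/L$ and $\zeta=e^{-\ps{p,p}/2}$. By \eqref{eq:in}, $\bv T_1\Psi\approx e^{\Delta/2}\bv\Psi$ in $L^2(L\cK)$. Together with \eqref{eq:uplane}, this gives $u_{T_1\Psi}\approx\zeta u_\Psi$. Then \eqref{eq:inj} yields \eqref{eq:quasi}. It follows that $\bv\Psi\approx\zeta^{-1}e^{\Delta/2}\bv\Psi\approx\Psi^{\rm pl}$ in $L^2(L\cK)$, with $A_s=A'_s/\zeta$.

It remains to show that $\Psi\approx\bv\Psi$ on $L\cK$. Let $N=\lfloor L\rfloor$ and write
\[
T_N-T_N^\emptyset=\sum_{k<N}T_k^\emptyset\,(T_1-T_1^\emptyset)\,T_{N-k-1}.
\]
In a time $k\leq L$, Brownian motion travels a distance proportional to $L$ with negligible probability. By \eqref{eq:in}, the operator $\one_{L\cK}(T_N-T_N^\emptyset)$ therefore has negligible norm. Since $\zeta^{N}\to1$, we get $\Psi\approx\zeta^{-N}T^\emptyset_N\Psi$ in $L^2(L\cK\times\Omega)$. Finally $\|(1-\bv)T_N^\emptyset\|\leq e^{-N}$.
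\end{proof}

\section{Reflection on the walls and the quantization condition}\label{sec:walls}
Proposition~\ref{prop:waves} leaves only finitely many unknowns, namely $p$ and the $A_s$. To determine them it is enough to look at one point in the interior of each face of the alcove. Near such a point the theory is Liouville CFT times a free field. In Subsections~\ref{ss:lio} and~\ref{ss:wall} the index $i\in\{0,\dots,r\}$ is fixed.

\subsection{The Liouville reflection coefficient}\label{ss:lio}
Let $T_t^{\rm L}$ be the semigroup of Subsection~\ref{ss:frame} for a scalar field with zero mode $x\in\R$ and a single exponential, with coupling $\gamma_i$ and cosmological constant $1/(\pi l(\gamma_i^2/4))$. Set
\[
Q=\frac{\gamma_i}2+\frac2{\gamma_i},\qquad G(k)=\Gamma\Big(1+\frac{\ii\gamma_ik}2\Big)\Gamma\Big(1+\frac{2\ii k}{\gamma_i}\Big).
\]
Thus $G_{e_i}(p)=G(\ps{p,e_i}/|e_i|)$. Up to the additive constant $Q^2/2$, the generator of $T^{\rm L}_t$ is the Liouville Hamiltonian of \cite{GKRV}. For real $\alpha<Q$ the Vertex Operator is
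\[
V_\alpha(x,\varphi)=e^{(\alpha-Q)x}\,\E\Big[\exp\Big(-\frac{e^{\gamma_ix}}{\pi l(\gamma_i^2/4)}\int_\D|w|^{-\gamma_i\alpha}M_i^*(d^2w)\Big)\Bigm|Y_0=\varphi\Big].
\]

\begin{thmcite}[{\cite[Theorem 1.2]{BGKRV}}]\label{thm:BGKRV}
The map $\alpha\mapsto V_\alpha$ extends analytically to $\C$. For every $\beta>0$, the function $e^{\beta(x\wedge0)}V_\alpha$ is analytic in the strip $|\operatorname{Re}\alpha-Q|<\beta$ with values in $L^2$. For $k>0$ and $R(k)=-G(k)/G(-k)$, we have $V_{Q+\ii k}=R(k)V_{Q-\ii k}$, and
\[
V_{Q+\ii k}-e^{\ii kx}-R(k)e^{-\ii kx}
\]
is square integrable on $\{x<0\}$.
\end{thmcite}

We will use this result in the following form. Write $\|F\|_\beta=\|e^{\beta x}F\|$.

\begin{lemma}\label{lem:jost}
Let $0<\beta<\gamma_i/8$. The function $\psi_k=G(-k)V_{Q+\ii k}/(2\ii k)$ is even in $k$, and holomorphic in $|k|<\beta$ for the norm $\|\cdot\|_\beta$. It satisfies $T_t^{\rm L}\psi_k=e^{-tk^2/2}\psi_k$ and
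\begin{equation}\label{eq:jost}
\big((T_1^\emptyset-T_1^{\rm L})e^{\ii kx},\psi_k\big)=-\tfrac12\,e^{-k^2/2}\,G(k).
\end{equation}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:BGKRV}, $G(-k)V_{Q+\ii k}$ is odd in $k$. So $\psi_k$ is even and regular at $k=0$. The eigenvalue equation for $V_\alpha$ holds for real $\alpha<Q$ by the Markov property and the Girsanov theorem, and it extends by analyticity. Combined with \eqref{eq:out}, it improves the weight $e^{\beta(x\wedge0)}$ to $e^{\beta x}$.

By \eqref{eq:in}, the function $\mathsf J(k',k)=((T_1^\emptyset-T_1^{\rm L})e^{\ii k'x},\psi_k)$ is holomorphic for $|k|,|k'|<\beta$. Take $0<k<\beta$ and $k'=k-\ii\eps$ with $\eps>0$ small. The pairing $(e^{\ii k'x},\psi_k)$ then converges. By symmetry of $T_1^{\rm L}$,
\[
\mathsf J(k',k)=\big(e^{-k'^2/2}-e^{-k^2/2}\big)\,(e^{\ii k'x},\psi_k).
\]
As $\eps\to0$, the first factor is equivalent to $\ii k\eps\,e^{-k^2/2}$. By Theorem~\ref{thm:BGKRV}, the second one equals $-G(k)/(2\ii k\eps)+O(\eps^{-1/2})$. This proves \eqref{eq:jost} for $0<k<\beta$, and therefore for $|k|<\beta$.
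\end{proof}

\subsection{Reflection on one wall}\label{ss:wall}
We first fix the geometry. Let $y_i$ be a point in the relative interior of the $i$-th face of $\cA$. Use the coordinates
\[
c=Ly_i+x\,\frac{e_i}{|e_i|}+x',\qquad x\in\R,\quad x'\in e_i^\perp.
\]
The alcove $L\cA$ lies in $\{x<0\}$. By \eqref{eq:norm}, $T_t^{\{i\}}$ is the tensor product of $T_t^{\rm L}$ with the free semigroup in the directions orthogonal to $e_i$.

Choose $b>0$ with $4\pi Kb\leq1$, so small that the set $\{|x|\leq2bL,\ |x'|\leq2bL\}$ stays at distance at least $bL$ from the other walls. In this subsection $\eta$ denotes a smooth probability density supported in the unit ball of $e_i^\perp$, and $\eta_h$ is its rescaling to the ball of radius $h$. (If $r=1$ there is no variable $x'$, and $\eta_h=1$.) Set
\[
C_1=1+\|\Delta\eta\|_1,\qquad a=\frac b{16\sqrt{C_1}},\qquad\cS=\Big\{|x+aL|\leq\frac{aL}2,\ |x'|\leq2bL\Big\}.
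\]
The set $\cS/L$ is a compact subset of $\cA$ which does not depend on $L$. We apply Proposition~\ref{prop:waves} with a compact $\cK$ containing the $r+1$ sets obtained in this way. We fix $\varpi\in\Sigma$ and write $\Psi=\Psi_\varpi$.

\begin{proposition}\label{prop:wall}
For every $s\in W$,
\[
A_s\,e^{\ii L\ps{sp,y_i}}\,G_{e_i}(sp)+A_{s_is}\,e^{\ii L\ps{s_isp,y_i}}\,G_{e_i}(-sp)\approx0.
\]
\end{proposition}

\begin{proof}
We pair $\Psi$ with an approximate eigenfunction $\Xi$ of $T_1^{\{i\}}$ which has compact support in $x'$. Its construction uses cutoff functions of Ehrenpreis type \cite[\S\S1.3--1.4]{Hor}.

Let $\kappa_0>0$ be such that the errors in \eqref{eq:quasi} and \eqref{eq:plane} are $O(e^{-\kappa_0L})$. By \eqref{eq:in} and duality we may also assume that
\begin{equation}\label{eq:onewall}
\big\|(T_1-T_1^{\{i\}})\one_{|x|,|x'|\leq bL}\big\|\leq Ce^{-\kappa_0L}.
\end{equation}
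Only now do we fix $\beta\in(0,\gamma_i/8)$, with $\beta a<\kappa_0$. As before, $\zeta=e^{-\ps{p,p}/2}$.

\emph{Step 1: the test function.} Expand $\psi_k=\sum_nk^{2n}\psi^{(n)}$. By Cauchy's estimate, $\|\psi^{(n)}\|_\beta\leq C(2/\beta)^{2n}$. Set
\[
h=4\sqrt{C_1}/\beta,\qquad N=\lfloor2\beta aL\rfloor,\qquad\mathbf D=\ps{p,p}+\Delta_{x'}.
\]
Let $\mathsf q$ be a polynomial on $e_i^\perp$, of fixed degree and with bounded coefficients, to be chosen in Step~3. Define
\[
g_0=\eta_{bL/2}*\eta_h^{*N},\qquad g=\mathsf q(\ii L\nabla)g_0,\qquad\Xi=\sum_{n<N}\psi^{(n)}\otimes\mathbf D^ng.
\]
Since $Nh\leq bL/2$, these functions are supported in $\{|x'|\leq bL\}$. For large $L$ we have $\|\mathbf D\eta_h\|_1\leq C_1h^{-2}=(\beta/4)^2$. Let $\mathsf q(\ii L\nabla)$ act on $\eta_{bL/2}$, and let each factor $\mathbf D$ act on a different copy of $\eta_h$. We obtain $\|\mathbf D^ng\|_2\leq C(\beta/4)^{2n}$ for $n\leq N$. In particular $\|\Xi\|_\beta\leq C$.

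Expanding the eigenvalue equation of Lemma~\ref{lem:jost} in $k$ gives $\frac d{dt}T_t^{\rm L}\psi^{(n)}=-\frac12T^{\rm L}_t\psi^{(n-1)}$, with $\psi^{(-1)}=0$. The sum therefore telescopes:
\[
\frac d{dt}\Big(e^{t\ps{p,p}/2}\,T_t^{\{i\}}\Xi\Big)=\frac12e^{t\ps{p,p}/2}\,T_t^{\{i\}}\big(\psi^{(N-1)}\otimes\mathbf D^Ng\big).
\]
Integrating over $t\in[0,1]$, we obtain
\begin{equation}\label{eq:Xi}
\big\|e^{|x'|/L}(T_1^{\{i\}}-\zeta)\Xi\big\|_\beta\leq C4^{-N}\leq Ce^{-2\beta aL}.
\end{equation}

\emph{Step 2: pairing with $\Psi$.} Let $\one_+=\one_{x>-aL}$ and $\mathsf R=(T_1^{\{i\}}-\zeta)\one_+\Xi$. We have $\|\one_+\Xi\|\leq Ce^{\beta aL}$ and $\|\one_{x>bL}\Xi\|\leq Ce^{-\beta bL}$. Since $\beta a<\kappa_0$, the estimates \eqref{eq:onewall} and \eqref{eq:quasi} give
\begin{equation}\label{eq:pair}
(\Psi,\mathsf R)\approx\big(\Psi,(T_1-\zeta)\one_+\Xi\big)=\big((T_1-\zeta)\Psi,\one_+\Xi\big)\approx0.
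\end{equation}

We claim that $\Psi$ can be replaced by $\Psi^{\rm pl}$ in $(\Psi,\mathsf R)$. On $\cS$ the error is $O(e^{(\beta a-\kappa_0)L})$, by \eqref{eq:plane}. Outside $\cS$, use the weight $\omega=e^{(|x|+|x'|)/L}$. Since $L\operatorname{Im}p\to0$, we have $|\Psi^{\rm pl}|\leq CL^{-r/2}\omega^{1/2}$, so that $\|\omega^{-1}(\Psi-\Psi^{\rm pl})\|\leq C$. It is thus enough to show that $\|\omega\one_{\cS^c}\mathsf R\|$ is negligible. Write
\[
\mathsf R=\one_+(T_1^{\{i\}}-\zeta)\Xi+[T_1^{\{i\}},\one_+]\,\Xi.
\]
On $\{x>-aL\}$ we have $\omega\leq Ce^{\beta aL}e^{\beta x+|x'|/L}$. By \eqref{eq:Xi}, the first term therefore contributes $O(e^{-\beta aL})$. The value of the second term at $c$ only involves increments $B_1$ for which $c$ and $c+B_1$ lie on opposite sides of $\{x=-aL\}$, and $c+B_1$ lies in the support of $\Xi$. For such increments, $\omega(c)$ is at most $Ce^{\beta aL+C|B_1|}$ times the value of $e^{\beta x}$ at $c+B_1$. If $c\notin\cS$, they also satisfy $|B_1|\geq aL/2$. So the second term contributes $O(e^{-\kappa L^2})\|\Xi\|_\beta$. This proves the claim.

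Now $T_1^\emptyset\Psi^{\rm pl}=\zeta\Psi^{\rm pl}$. Hence \eqref{eq:pair} becomes $((T_1^\emptyset-T_1^{\{i\}})\Psi^{\rm pl},\one_+\Xi)\approx0$. By \eqref{eq:in},
\[
\big[(T_1^\emptyset-T_1^{\{i\}})\Psi^{\rm pl}\big](c)\leq C\,(1\wedge e^{\gamma_ix/4})\,\omega^{1/2}.
\]
Since $\beta<\gamma_i/8$, the cutoff $\one_+$ can be removed at a negligible cost:
\begin{equation}\label{eq:pair2}
\big((T_1^\emptyset-T_1^{\{i\}})\Psi^{\rm pl},\Xi\big)\approx0.
\end{equation}

\emph{Step 3: evaluation.} Decompose $sp=k_se_i/|e_i|+q_s$ with $q_s\perp e_i$, so that $k_s^2=\ps{p,p}-\ps{q_s,q_s}$. With the notation $\hat g(q)=\int e^{\ii\ps{q,x'}}g(x')dx'$, we have $\widehat{\mathbf D^ng}(q_s)=k_s^{2n}\hat g(q_s)$. The left-hand side of \eqref{eq:pair2} is thus
\[
L^{-r/2}\sum_sA_s\,e^{\ii L\ps{sp,y_i}}\,e^{-\ps{q_s,q_s}/2}\,\hat g(q_s)\,\Big((T_1^\emptyset-T_1^{\rm L})e^{\ii k_sx},\sum_{n<N}k_s^{2n}\psi^{(n)}\Big).
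\]
As $k_s=O(1/L)$, the partial sum differs from $\psi_{k_s}$ by a negligible amount. Lemma~\ref{lem:jost} then yields
\begin{equation}\label{eq:sum}
\sum_sA_s\,e^{\ii L\ps{sp,y_i}}\,G_{e_i}(sp)\,\mathsf q(Lq_s)\,\hat g_0(q_s)\approx0.
\end{equation}
The function $g_0$ is a probability density, and $|\ps{q_s,x'}|\leq1/2$ on its support. Hence $|\hat g_0(q_s)|\geq1/3$.

We have $q_{s_is}=q_s$. The limit of $Lq_s$ is the projection of $2\pi s\varpi$ on $e_i^\perp$. Two points of the orbit of $\varpi$ with the same projection are equal or exchanged by $s_i$, since they have the same norm. So these limits are different for different pairs $\{s,s_is\}$. We can therefore choose $\mathsf q$ so that $\mathsf q(Lq_s)$ equals $1$ on a given pair and $0$ on the others. Then \eqref{eq:sum} is the desired relation.
\end{proof}

\subsection{Successive reflections: proof of Theorem~\ref{thm:main}}
For $\hat w\in\hat W$ with linear part $w$, set
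\[
\mathsf a(\hat w)=A_{w^{-1}}\,e^{-\ii L\ps{p,\hat w(0)}}.
\]
Then $A_{w^{-1}}e^{\ii L\ps{w^{-1}p,y}}=\mathsf a(\hat w)e^{\ii L\ps{p,\hat wy}}$ for all $y$. Since $\hat s_iy_i=y_i$, Proposition~\ref{prop:wall} with $s=w^{-1}$ reads
\begin{equation}\label{eq:step}
\mathsf a(\hat w\hat s_i)\approx-e^{2\ii\delta_{we_i}(p)}\,\mathsf a(\hat w).
\end{equation}
The alcoves $\hat w\cA$ and $\hat w\hat s_i\cA$ are separated by a mirror of type $\pm we_i$, and $we_i$ points from the first to the second. In other words, crossing a mirror multiplies the amplitude by the Liouville reflection coefficient of that mirror.

Let $\mathbf t\in\Lambda$, and take a reduced word for the translation by $\mathbf t$. This word has even length. The corresponding sequence of alcoves crosses exactly once each mirror separating $\cA$ from $\cA+\mathbf t$, and no other mirror \cite[\S4.5]{Hum}. For $e\in\Phi$ with $\ps{e,\mathbf t}>0$, there are $m_e\ps{e,\mathbf t}$ such mirrors of type $\pm e$, and all of them are crossed in the direction of $e$. Multiply the relations \eqref{eq:step} along the word, and use $\delta_{-e}=-\delta_e$. Since $A_{\rm Id}$ has a non-zero limit, we get
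\[
e^{-\ii L\ps{p,\mathbf t}}\approx\exp\Big(\ii\sum_{e\in\Phi}m_e\ps{e,\mathbf t}\,\delta_e(p)\Big).
\]
Thus $\ps{Lp+\sum_em_e\delta_e(p)e,\mathbf t}$ is at a negligible distance from $2\pi\Z$. This number converges to $2\pi\ps{\varpi,\mathbf t}$. Letting $\mathbf t$ range over a basis of $\Lambda$, we obtain
\[
Lp+\sum_{e\in\Phi}m_e\delta_e(p)\,e\approx2\pi\varpi.
\]
The sum over $e$ is a Lipschitz function of $p$ near $0$, independent of $L$. Comparing with \eqref{eq:QC}, we conclude that $p\approx p_\varpi(L)$.

By \eqref{eq:quasi}, the matrix of $T_1=e^{-\bH}$ in the asymptotically orthonormal basis $(\Psi_\varpi)_{\varpi\in\Sigma}$ of $\cE_L$ is, up to a negligible error, diagonal with entries $e^{-|p_\varpi(L)|^2/2}$. By Gershgorin's theorem, its eigenvalues can be matched with these entries, with multiplicity, up to a negligible error. Taking logarithms completes the proof of Theorem~\ref{thm:main}.\qed

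\end{document}
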